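\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{rmrk}[theorem]{Remark}
\newenvironment{remark}{\begin{rmrk}\em}{\end{rmrk}}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\MD}{\mathcal{MD}}
\newcommand{\eps}{\varepsilon}
\newcommand{\qed}{\hfill{\small Q.E.D.}\par\medskip}
\newcommand{\proof}{\noindent\textsc{Proof.} }
\newcommand{\proofof}[1]{\noindent\textsc{Proof of {#1}.} }

\begin{document}

\title{\textbf{The dimension of irrational parameters for circle maps with
breaks and dilation tori}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider increasing families of circle homeomorphisms whose derivative
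jumps at finitely many \emph{break points}. The jumps are allowed to cancel
one another, as they do for piecewise linear maps. We prove that: (1) the
parameters outside all Arnol'd tongues of period at most $Q$ have measure
$O(Q^{-\kappa})$, for some $\kappa>0$; (2) the parameters with irrational
rotation number have Hausdorff dimension strictly between 0 and 1. We then
turn to dilation tori with two singularities and a given multiplier. In their
five-dimensional moduli space, we show that the tori with a minimal vertical
foliation form a set of Hausdorff dimension strictly between 4 and 5. This
answers both parts of a question of Ghazouani.
\end{abstract}

\section{Introduction}

In an increasing family of circle homeomorphisms, the rotation number
typically takes each rational value on a whole interval of parameters, called
an \emph{Arnol'd tongue}. How much room the tongues leave for irrational
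rotation numbers depends on the regularity of the maps. For smooth
diffeomorphisms the irrational parameters have positive measure \cite{a,h77}.
For maps with a critical point they have measure zero \cite{s}, and Graczyk
and \'Swi\c{a}tek proved that their Hausdorff dimension lies in $[1/3,1)$
\cite{gs}.

A third classical class consists of maps with \emph{break points}, where the
two one-sided derivatives are positive and different. Khanin and Vul proved
that the irrational parameters have measure zero when there is one break
\cite{kv}. Khmelev treated several breaks, under a nondegeneracy condition on
the jumps \cite{k}. The difficulty with several breaks is that one jump can
undo another along an orbit. For piecewise linear maps the jumps of
$\log Df$ add up to zero, and the cancellation can be complete \cite{h79,gmm}.

Such maps are the first-return maps of the directional foliations of
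\emph{dilation tori}, which are obtained by gluing parallel sides of polygons
through translations and positive homotheties. Ghazouani \cite{g} studied the
five-dimensional moduli space $\MD(\lambda)$ of triangulable dilation tori
with two singular points of multipliers $\lambda^{\pm1}$. He proved that the
set $E$ of tori with a minimal vertical foliation has measure zero. He then
asked whether the Hausdorff dimension of $E$ is less than 5, and whether it is
more than 4 \cite[Question~5]{g}.

One special family is understood in detail. Lenci, Bonanno and Cristadoro
\cite{lbc} reduce the internal-wave billiard in a trapezoid to a circle map
with two breaks, and then to a dilation torus. They show that a rational
rotation number has no tongue exactly when the two breaks lie on one periodic
orbit and cancel. Adapting \cite{bfg}, they confine the irrational parameters
to the limit set of a Veech group of the second kind, and such a set has
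dimension less than 1 \cite{b}. This route needs a large group of affine
symmetries. We know of no earlier bound on the dimension, for maps with
breaks, in the absence of such a group.

In this paper we obtain the following results.
\begin{itemize}
\item[(1)] In a monotone family with any number of breaks, of any sizes, the
parameters with no periodic orbit of period at most $Q$ have measure
$O(Q^{-\kappa})$.
\item[(2)] If the rotation number is not constant, the irrational parameters
have Hausdorff dimension strictly between 0 and 1.
\item[(3)] For every $\lambda>1$ one has $4<\dim_H E<5$. On every single torus
of $\MD(\lambda)$, the minimal directions have dimension strictly between 0
and 1.
\end{itemize}

The idea is to distinguish between breaks that share
an orbit and breaks that do not, at every scale; a similar alternative appears
in \cite{lbc} for periodic orbits. At a scale where one break
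stays away from the orbits of the others, the invariant measure moves a
definite distance away from Lebesgue measure, in the sense of relative
entropy. Each such scale shortens the corresponding parameter interval by a
definite factor. Monotonicity makes the other scales rare.

Several ingredients have precedents. That uncancelled breaks make the
invariant measure singular goes back to Herman \cite{h79}; see also
\cite{dlm}. Comparing parameter intervals with intervals of rotation numbers
is in the spirit of \cite{h77,t,gs}. Summing entropy over scales is a standard
device in fractal geometry \cite{hs}. Our count of the bad scales is a
one-dimensional relative of Masur's count of short saddle connections
\cite{m}.

Statements (1) and (2) are contained in Theorem \ref{thm-main}, which is the
subject of Section \ref{sec-maps}. Section \ref{sec-tori} deals with dilation
tori and proves (3). The estimate on the bad scales is proved in Appendix
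\ref{app}.

\section{Circle maps with breaks}\label{sec-maps}

Let $T$ be a compact interval. For $t\in T$, let $F_t:\R\to\R$ be a lift of
an orientation-preserving homeomorphism $f_t$ of $\R/\Z$, and let
$\rho(t)\in\R$ be its rotation number. We call the family \emph{admissible}
if $F_t(x)$ is continuous in $(t,x)$ and there are $C^1$ functions
\[
 b_1(t)<\dots<b_B(t)<b_{B+1}(t):=b_1(t)+1
\]
with the following properties. Here $v_j(t):=F_t(b_j(t))$, and $D$ is the
right derivative in $x$.
\begin{itemize}
\item[(H1)] $F$ is $C^1$ on each closed strip $\{b_j(t)\le x\le b_{j+1}(t)\}$,
with $DF_t>0$. The function $\log DF_t$ is $K$-Lipschitz between consecutive
break points, and its total variation on the circle is at most $V$.
\item[(H2)] The jump of $\log DF_t$ at $b_1(t)$ has modulus at least
$\sigma>0$.
\item[(H3)] One has $1\le\partial_tF\le\Lambda$ and
$-\Lambda\le b_j'\le0\le v_j'\le\Lambda$. Moreover $v_i'-b_j'>0$ for all
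$i,j$.
\end{itemize}
The lower bound 1 in (H3) is a normalization of $t$. We refer to
$B,K,V,\sigma,\Lambda$ as the \emph{data}. The basic example is $F_t=F+t$,
where $F$ is piecewise $C^2$, with positive one-sided derivatives and at
least one break.

Let $\cP_Q$ be the set of $t\in T$ for which $\rho(t)$ is not a fraction with
denominator at most $Q$, and set $\cP_\infty:=\{t\in T:\rho(t)\notin\Q\}$.
Let $\Delta_A$ be the Hausdorff dimension of the set of irrationals in $(0,1)$
whose partial quotients are all at most $A$. Jarn\'\i k \cite{j} proved that
$\Delta_A>0$ for $A\ge2$, and that $\Delta_A\to1$ as $A\to\infty$.

\begin{theorem}\label{thm-main}
For an admissible family there are constants $\kappa>0$ and $C_*$ such that:
\begin{itemize}
\item[(i)] $|\cP_Q|\le C_*Q^{-\kappa}$ for all $Q\ge1$.
\item[(ii)] For $0<r<1$, the set $\cP_\infty$ is covered by
$C_*r^{-2/(2+\kappa)}$ intervals of length $r$. Hence
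$\dim_H\cP_\infty\le2/(2+\kappa)<1$.
\item[(iii)] If $\rho$ is not constant on $T$ then, for every integer $A\ge2$,
\[
 \dim_H\cP_\infty\ge\frac{\Delta_A}{1+6V(A+1)}>0 .
\]
\end{itemize}
The exponent $\kappa$ depends only on the data. The constant $C_*$ depends
also on $|T|$ and on lower bounds for $b_{j+1}-b_j$ and $v_i'-b_j'$.
\end{theorem}

\begin{remark}
By \emph{(iii)}, the dimension tends to 1 as $V\to0$, so no exponent $\kappa$
works for all families. Also, the strict inequality in (H3) cannot be dropped.
If $\phi$ has one break, the maps $x\mapsto\phi^{-1}(\phi(x)+t)$ have two
breaks on the same orbit and no tongues at all.
\end{remark}

Beyond each endpoint $t_0$ of $T$ we extend the family by
$F_t:=F_{t_0}+t-t_0$. The bounds (H1)--(H3) persist, with $t$-derivatives
understood from the right, and $\rho:\R\to\R$ is now continuous,
nondecreasing and onto.

\paragraph{Notation.} The letters $c,C>0$ and $\theta\in(0,1)$ denote
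constants depending only on the data; $c$ and $C$ may change from line to
line. We write $X\asymp Y$ for $cY\le X\le CY$. The letter $C_*$ denotes
constants of the kind allowed in the theorem. We often omit $t$, and we write
$x_i:=F^i(x)$.

Given integers $a_0\in\Z$ and $a_1,\dots,a_n\ge1$, the corresponding
\emph{cylinder of level $n$} is the open interval of parameters
\[
 J:=\{t\in\R:\ \rho(t)=[a_0;a_1,\dots,a_n,z]\text{ for some real }z>1\}.
\]
For $t\in J$ we put $a_{n+1}:=\lfloor z\rfloor$. The convergents are
$p_j/q_j$, with $p_{-1}=1$ and $q_{-1}=0$. For $-1\le j\le n$, let $I_j(x)$ be
the interval with endpoints $x$ and $F^{q_j}(x)-p_j$, and set
\[
 d_j(x):=|I_j(x)|,\qquad S_n(t):=\int_0^1\frac{dx}{d_{n-1}(x)^2}.
\]
\medskip

Our first lemma collects estimates of Denjoy type. We include the proof
because we need them for rational rotation numbers too.

\begin{lemma}\label{lem-phase}
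Let $t$ belong to a cylinder of level $n\ge0$. For all $x$:
\begin{itemize}
\item[(a)] $|\log Df^{q_j}(x)|\le2V$ for $j\le n$, so that $d_j$ is
$C$-Lipschitz;
\item[(b)] $Df^k(x)\asymp d_{n-1}(x_k)/d_{n-1}(x)$ for $0\le k\le q_n$;
\item[(c)] $d_{n-1}(y)\asymp d_{n-1}(x)$ for $y\in I_{n-1}(x)\cup I_n(x)$;
\item[(d)] $d_n(x)\le C\theta^{\,n-j}d_j(x)$ for $-1\le j\le n$;
\item[(e)] $S_n\asymp\sum_{i=0}^{q_n-1}1/d_{n-1}(x_i)$.
\end{itemize}
\end{lemma}

\proof The number $\rho$ lies strictly between $p_n/q_n$ and
$(p_n+p_{n-1})/(q_n+q_{n-1})$. Hence orbit segments with $2q_n+q_{n-1}$ points
are ordered as for an irrational rotation in the same range. In particular,
the intervals
\begin{equation}\label{tiling}
 f^iI_{n-1}(x)\quad(0\le i<q_n),\qquad f^iI_n(x)\quad(0\le i<q_{n-1})
\end{equation}
tile the circle, and the first $q_n$ images of $I_n(x)$ have disjoint
interiors too. So, for $k\le q_n$, the function $\log Df^k$ oscillates by at
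most $V$ on $I_{n-1}(x)$ and on $I_n(x)$. This gives (b).

Any point of the circle is $f^i(y)$, with $i<q_n$ and
$y\in I_{n-1}(x)\cup I_n(x)$. We have
\[
 \log Df^{q_n}(f^iy)-\log Df^{q_n}(y)=\log Df^i(f^{q_n}y)-\log Df^i(y),
\]
which has modulus at most $V$. Thus $\log Df^{q_n}$ oscillates by at most $2V$
on the circle. Since $Df^{q_n}$ has mean 1, (a) follows for $j=n$. The same
argument applies at the lower levels.

Put $G:=F^{q_{n-1}}-p_{n-1}$. If $y\in I_{n-1}(x)$, then
$I_{n-1}(y)\subset I_{n-1}(x)\cup GI_{n-1}(x)$ and
$I_{n-1}(x)\subset G^{-1}I_{n-1}(y)\cup I_{n-1}(y)$. Moreover
$GI_n(x)\subset I_{n-1}(x)$. With (a), these inclusions give (c) and
$d_n\le Cd_{n-1}$. For $0\le j<n$, splitting $I_{j-1}(x)$ along an orbit of
$f^{q_j}$ yields
\begin{equation}\label{split}
 d_{j-1}(x)=d_{j+1}(x)+\sum_{i=0}^{a_{j+1}-1}d_j(x_{q_{j-1}+iq_j}).
\end{equation}
The term $i=0$ is at least $cd_j(x)\ge cd_{j+1}(x)$. Hence
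$d_{j+1}\le\theta^2d_{j-1}$, and (d) follows. To obtain (e), integrate
$d_{n-1}^{-2}$ over the intervals (\ref{tiling}), using (c) and (d).
\qed

\begin{lemma}\label{lem-param}
Let $J$ be a cylinder of level $n$. Then:
\begin{itemize}
\item[(a)] $|J|\asymp1/S_n(t)$ for every $t\in J$;
\item[(b)] $|\{t\in J:a_{n+1}\ge i\}|\le C|J|/i$ for every $i\ge1$;
\item[(c)] every cylinder of level $m\ge n$ in $J$ has length at most
$C\theta^{\,m-n}|J|$.
\end{itemize}
\end{lemma}

\proof As $t$ increases, orbit points do not move left and break points do not
move right. So the chain rule holds for right derivatives. By Lemma
\ref{lem-phase}(b), for $1\le k\le q_n$,
\begin{equation}\label{chain}
 \partial_tF^k(x)=\sum_{i=1}^kDf^{k-i}(x_i)\,\partial_tF(x_{i-1})
 \asymp d_{n-1}(x_k)\sum_{i=1}^k\frac1{d_{n-1}(x_i)}.
\end{equation}
Together with Lemma \ref{lem-phase}(c) and (e), this gives
\begin{equation}\label{speeds}
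 |\partial_td_n(x)|\asymp d_{n-1}(x)S_n,\qquad
 |\partial_td_{n-1}(x)|\le Cd_{n-1}(x)S_n .
\end{equation}
Let $t_0$ be the endpoint of $J$ where $\rho=p_n/q_n$. As $t$ moves away from
$t_0$, $d_n(x)$ increases and $d_{n-1}(x)$ does not. Hence the ratio
$\omega(x,t):=d_n(x)/d_{n-1}(x)$, which lies in $(0,C]$, increases with speed
$\asymp S_n(t)$. It follows that $\int_JS_n\,dt\le C$. By (\ref{speeds}),
$\log d_{n-1}(x)$ varies by at most $C$ over $J$, for every $x$. So the values
of $S_n$ on $J$ are comparable to one another, and $|J|S_n\le C$.

Now choose $x$ with $F_{t_0}^{q_n}(x)=x+p_n$. Then $\omega(x,t)\to0$ as
$t\to t_0$. On the subcylinder where $a_{n+1}=1$, (\ref{split}) gives
$\omega(x,t)\ge c$. Thus $|J|S_n\ge c$, which completes (a).

If $a_{n+1}\ge i\ge2$, then $I_{n-1}(x)$ contains $i-1$ consecutive intervals
of the form $I_n(y)$. For one of them, $\omega(y,t)\le C/i$. Since
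$\omega(y,t)\ge c|t-t_0|/|J|$, we get (b). Finally, (c) follows from (a) and
Lemma \ref{lem-phase}(d).
\qed

We now describe the scales at which the break $b_1$ is not cancelled. Call
$t$ \emph{irrational} if $\rho(t)\notin\Q$. Denjoy's theorem holds whenever
$\log Df$ has bounded variation \cite[Chap.~VI]{h79}. So, for irrational $t$,
there is a lift $H$ of a circle homeomorphism with $H\circ F=H+\rho$. Set
\[
 \beta_j:=H(b_j),\qquad\eta_n:=|q_n\rho-p_n|,
\]
and let $\|\cdot\|$ be the distance to $\Z$. Recall that, for $n\ge1$,
\begin{equation}\label{cf}
 \frac1{2q_{n+1}}<\eta_n<\frac1{q_{n+1}},\qquad\eta_{n+2}<\frac{\eta_n}2,
 \qquad\|l\rho\|\ge\eta_n\ \text{ if }0<|l|\le q_n .
\end{equation}
Given positive integers $k$ and $A$, we say that the level $n\ge1$ is
\emph{good} for $t$ if:
\begin{itemize}
\item[(G1)] $a_{n+1},\dots,a_{n+k+1}\le A$;
\item[(G2)] $\|\beta_1+l\rho-\beta_j\|>\eta_{n+k}$ for $2\le j\le B$ and
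$|l|\le q_n$.
\end{itemize}

\begin{lemma}\label{lem-entropy}
There is $k_0$, depending only on the data, with the following property. For
$k\ge k_0$ and any $A$, there is $c_1=c_1(k,A,\sigma)>0$ such that
\[
 S_M(t)\ge c\,q_M^2\,e^{c_1\nu}
\]
whenever $t$ is irrational and has $\nu$ good levels $n\le M-k-3$.
\end{lemma}

\proof Let $g:=H^{-1}$. For $r>0$ define
\[
 \ell_r(y):=g(y+r)-g(y),\qquad
 \mathcal D(r):=\int_0^1\log\frac r{\ell_r(y)}\,dy .
\]
The function $\ell_r$ has period 1 and mean $r$, so $\mathcal D(r)\ge0$ by
Jensen's inequality. Write $\eta:=\eta_{M-1}$. In Lemma \ref{lem-phase}(e),
put $x=g(y)$ and integrate in $y$. Jensen's inequality then gives
\begin{equation}\label{jensen}
 S_M\ge c\,q_M\int_0^1\frac{dy}{\ell_\eta(y)}
 \ge c\,\frac{q_M}\eta\,e^{\mathcal D(\eta)}
 \ge c\,q_M^2\,e^{\mathcal D(\eta)}.
\end{equation}
Set $R_r(y):=\log(\ell_r(y)/\ell_r(y-r))$. Since
$\ell_{2r}(y-r)=\ell_r(y-r)+\ell_r(y)$, we have
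\begin{equation}\label{increment}
 \mathcal D(r)-\mathcal D(2r)=\int_0^1\log\cosh\frac{R_r(y)}2\,dy\ \ge0 .
\end{equation}

Let $n\le M-k-3$ be a good level. By (\ref{cf}) there is a number
$r\in\{\eta,2\eta,4\eta,\dots\}$ with $2r\le\eta_{n+k}<4r$, and each $r$
arises from at most two levels. In view of (\ref{jensen}) and
(\ref{increment}), it suffices to bound the increment (\ref{increment}) from
below at this $r$, in terms of $k,A,\sigma$.

Let $U:=[\beta_1-\eta_{n+k},\beta_1+\eta_{n+k}]$. By (G2) and (\ref{cf}), for
$|l|\le q_n$ the arc $U+l\rho$ contains no $\beta_j$, except that $U$ itself
contains $\beta_1$. By Lemma \ref{lem-phase}(a) and (d),
\[
 |g(U+l\rho)|\le C\theta^k\,d_{n-1}(f^lb_1).
\]
By (\ref{tiling}), the sum of these lengths over $q_n$ consecutive values of
$l$ is at most $C\theta^k$. We choose $k_0$ so that $KC\theta^{k_0}\le\sigma/2$.

Consider the set
\[
 Y:=\bigcup_{i=0}^{q_n-1}\big((\beta_1-r,\beta_1)-i\rho\big)\subset\R/\Z,
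\]
which has measure $q_nr$. Take $y\in Y$, and follow the arc $g([y-r,y+2r])$
through $q_n$ applications of $f$. It meets exactly one break point, namely
$b_1$, and does so in the image of its middle piece $g((y,y+r))$. Let
$\sigma_1$ be the jump of $\log Df$ at $b_1$. For $x\in g([y-r,y])$ and
$x'\in g([y+r,y+2r])$, the choice of $k_0$ gives
\[
 \big|\log Df^{q_n}(x')-\log Df^{q_n}(x)-\sigma_1\big|\le\sigma/2 .
\]
Therefore the function
\[
 \Theta(y):=\log\frac{\ell_r(y+r)}{\ell_r(y-r)}=R_r(y)+R_r(y+r)
\]
satisfies $|\Theta(y+q_n\rho)-\Theta(y)|\ge\sigma/2$ on $Y$. It follows that
$|\Theta|\ge\sigma/4$ on a set of measure at least $q_nr/2$, and that
$|R_r|\ge\sigma/8$ on a set of measure at least $q_nr/4$. By (\ref{cf}) and
(G1),
\[
 q_nr\ge\frac{q_n}{8q_{n+k+1}}\ge\frac1{8(A+1)^{k+1}} .
\]
So (\ref{increment}) is at least
$\frac1{32}(A+1)^{-k-1}\log\cosh(\sigma/16)$, as required.
\qed

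The next proposition says that good levels are abundant. Its proof is given in
Appendix \ref{app}.

\begin{proposition}\label{prop-good}
One can choose $k\ge k_0$, $A$ and $c_2>0$, depending only on the data, so
that the following holds. Let $J_0$ be a cylinder of level $0$, let $N\ge1$,
and put $M:=2N+k+3$. Call a cylinder of level $M$ \emph{exceptional} if it
contains an irrational parameter with fewer than $N/2$ good levels in
$(N,2N]$. Then the exceptional cylinders in $J_0$ have total length at most
$C_*e^{-c_2N}$.
\end{proposition}

\proofof{Theorem \ref{thm-main}} At most $\Lambda|T|+3$ cylinders of level 0
meet $T$. Fix one of them, $J_0$, and note that $|J_0|\asymp1$.

Let $M=2N+k+3$. Every cylinder contains irrational parameters. So, by Lemmas
\ref{lem-param}(a) and \ref{lem-entropy}, a cylinder of level $M$ that is not
exceptional has length at most $Cq_M^{-2}e^{-c_1N/2}$. Its image under $\rho$
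has length at least $1/(2q_M^2)$, and these images are disjoint. Hence
$\sum q_M^{-2}\le2$, the sum being over the cylinders of level $M$ in $J_0$.
Adding the exceptional cylinders, we find $c_3>0$, depending only on the data,
such that
\begin{equation}\label{decay}
 \sum_{J\subset J_0\text{ of level }M}|J|\le C_*e^{-c_3M}.
\end{equation}
The left side is nonincreasing in $M$, so (\ref{decay}) holds for all $M$.

A parameter of $\cP_Q\cap J_0$ either lies in a cylinder of level $M$ or, for
some $1\le j\le M$, lies in a cylinder of level $j-1$ and has $q_j>Q$. By
Lemma \ref{lem-param}(b), $\int_J(a_{n+1}+1)^{1/2}dt\le C|J|$ for every
cylinder $J$ of level $n$. Since $q_j\le\prod_{i=1}^j(a_i+1)$, the integral of
$q_j^{1/2}$ over all the cylinders of level $j-1$ in $J_0$ is at most $C^j$.
By Markov's inequality,
\[
 |\cP_Q\cap J_0|\le C_*e^{-c_3M}+C^MQ^{-1/2},
\]
where we may assume $C>1$. Taking $M:=\lfloor\log Q/(4\log C)\rfloor$ proves
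\emph{(i)}.

The set $\cP_Q$ is a union of at most $C_*Q^2$ intervals. So it is covered by
$C_*Q^2+|\cP_Q|/r$ intervals of length $r$. The choice $Q:=r^{-1/(2+\kappa)}$
proves \emph{(ii)}.

For \emph{(iii)}, fix a cylinder $J\subset T$, of level $n_0$. In this
paragraph the constants may also depend on $J$ and $A$. Suppose that $t\in J$
is irrational and that $a_j\le A+1$ for all $j>n_0$. Every $0\le l<q_M$ can be
written as $\sum_{j<M}e_jq_j$ with $0\le e_j\le a_{j+1}$. So Lemma
\ref{lem-phase}(a) gives $Df^l\le Ce^{2V(A+1)M}$. From the tiling
(\ref{tiling}) we deduce that
\[
 1\le Cq_Me^{2V(A+1)M}d_{M-1}(x)\qquad\text{for all }x .
\]
Put $\chi:=1+6V(A+1)$. Since $e^{M-1}\le q_M^3$, we get
$S_M\le Cq_M^{2\chi}$. Hence the cylinder of level $M$ containing $t$ has
length at least $cq_M^{-2\chi}$.

Let $Z$ be the set of irrational $t\in J$ with $a_j\le A$ for all $j>n_0$.
Suppose that the expansions of $\rho(t)$ and $\rho(t')$, with $t,t'\in Z$,
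first differ at the index $n+1$. Then $|\rho(t)-\rho(t')|\le q_n^{-2}$. The
parameter $t$ lies between the two cylinders obtained by appending $(A+1)$ and
$(1,A+1)$ to its digits $a_0,\dots,a_{n+1}$. One of these separates $t$ from
$t'$. Therefore
\[
 |t-t'|\ge cq_n^{-2\chi}\ge c\,|\rho(t)-\rho(t')|^{\chi}.
\]
So $\rho|_Z$ is H\"older with exponent $1/\chi$. Its image is a M\"obius copy
of the set defining $\Delta_A$, whence $\dim_HZ\ge\Delta_A/\chi$.
\qed

\section{Dilation tori}\label{sec-tori}

A \emph{dilation surface} has an atlas with transition maps $z\mapsto az+b$,
$a>0$, away from finitely many conical singular points. The linear holonomy
around a singular point is its \emph{multiplier}. On a torus all cone angles
equal $2\pi$, so the foliation by lines of a given direction extends
topologically across the singular points. As in the introduction,
$\MD(\lambda)$ is the moduli space of tori with two singular points, of
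multipliers $\lambda>1$ and $\lambda^{-1}$, that admit a geodesic
triangulation. The set $E\subset\MD(\lambda)$ consists of the tori whose
vertical foliation is minimal.

\begin{theorem}\label{thm-tori}
For every $\lambda>1$ there is $\delta>0$ such that:
\begin{itemize}
\item[(i)] on every torus of $\MD(\lambda)$, the minimal directions form a set
of Hausdorff dimension between $\delta$ and $1-\delta$;
\item[(ii)] $4+\delta\le\dim_HE\le5-\delta$.
\end{itemize}
\end{theorem}

We first extend Theorem \ref{thm-main} to several parameters.

\begin{proposition}\label{prop-multi}
Let $Y\subset\R^d$ be a compact cube, and let $(F_y)_{y\in Y}$ be lifts with
$\sup_x|F_y(x)-F_{y'}(x)|\le L|y-y'|$. Assume that the families $t\mapsto F_y+t$
are admissible with common data, and that the gaps between their break points
are bounded below. Then
\[
 Z:=\{(y,t)\in Y\times[0,1]:\ F_y+t\text{ has irrational rotation number}\}
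\]
satisfies $d+\delta\le\dim_HZ\le d+1-\delta$, where $\delta>0$ depends only on
the data.
\end{proposition}

\proof Let $(y',t)\in Z$ and $|y-y'|\le r$. Then
$F_y+t-Lr\le F_{y'}+t\le F_y+t+Lr$. So there is $t'$, with $|t'-t|\le Lr$,
such that $F_y+t'$ has the same rotation number as $F_{y'}+t$. Apply Theorem
\ref{thm-main}\emph{(ii)} to $F_y+t$ on $[-1,2]$. For small $r$, it shows that
the part of $Z$ above the $r$-ball centered at $y$ is covered by
$O(r^{-2/(2+\kappa)})$ cubes of side $r$, uniformly in $y$. This gives the
upper bound.

By Theorem \ref{thm-main}\emph{(iii)}, the fiber of $Z$ above every $y$ has
dimension at least $\Delta_2/(1+18V)$. The lower bound follows from
Marstrand's slicing inequality: if all the fibers above a cube of $\R^d$ have
dimension at least $\delta$, the set has dimension at least $d+\delta$
\cite[Chap.~7]{f}.
\qed

\proofof{Theorem \ref{thm-tori}} We use the following description from
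\cite[Sect.~4.3]{g}. Every torus of $\MD(\lambda)$ has two disjoint closed
saddle connections $\gamma_1,\gamma_2$, one through each singular point. They
cut it into two dilation cylinders $\mathcal C_1,\mathcal C_2$. These are
quotients of planar sectors, of the same angle less than $\pi$, by homotheties
of ratios $\lambda_1,\lambda_2>1$, with $\lambda_1\lambda_2=\lambda$.

Apply the linear map that sends unit vectors along the two sides of the first
sector to the standard basis. Then $\mathcal C_1$ and $\mathcal C_2$ are
quotients of the first and third quadrants. A direction in the closure of
these quadrants has a closed leaf, so it is not minimal. Every other direction
is spanned by $(-1,e^\tau)$ for some $\tau\in\R$.

On the boundary circles of $\mathcal C_1$ use the coordinate
$\xi=\log|z|/\log\lambda_1$ mod 1. On those of $\mathcal C_2$ use
$\zeta=-\log|z|/\log\lambda_2$ mod 1. Shift each coordinate so that the
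singular point is at 0. The gluing along $\gamma_1$ and $\gamma_2$ is affine,
so in both cases it is the circle homeomorphism $\zeta=\phi(\xi)$ defined by
\[
 \frac{\lambda_1^{\xi}-1}{\lambda_1-1}
 =\frac{1-\lambda_2^{-\zeta}}{1-\lambda_2^{-1}},\qquad \xi,\zeta\in[0,1].
\]
The derivative $D\phi$ is a constant multiple of
$\lambda_1^\xi\lambda_2^\zeta$. So $\log D\phi$ increases by $\log\lambda$
along $(0,1)$ and drops by $\log\lambda$ at 0. In particular
$\lambda^{-1}\le D\phi\le\lambda$, and $\log D\phi$ is
$(\lambda\log\lambda)$-Lipschitz on $(0,1)$.

A leaf crosses $\mathcal C_1$ from $(x,0)$ to $(0,e^\tau x)$, and
$\mathcal C_2$ from $(0,-y)$ to $(-e^{-\tau}y,0)$. In our coordinates these
passages are rotations by
\[
 \alpha_i=\frac{\tau+s_i}{\log\lambda_i},\qquad i=1,2,
\]
where the constants $s_i$ record the positions of the singular points. Hence
the first-return map to $\gamma_2$ has the lift
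\begin{equation}\label{return}
 F(\xi)=\alpha_1+\phi^{-1}\big(\alpha_2+\phi(\xi)\big).
\end{equation}
The foliation is minimal exactly when the rotation number of $F$ is
irrational. If $\alpha_2\notin\Z$, then $F$ has two breaks, at $0$ and at
$\phi^{-1}(-\alpha_2)$. It satisfies (H1) and (H2) with
\[
 B=2,\qquad\sigma=\log\lambda,\qquad V=4\log\lambda,\qquad
 K=(1+\lambda^2)\lambda\log\lambda .
\]

To prove \emph{(i)}, let $\tau$ vary in a compact interval on which
$\alpha_2\notin\Z$. The rates $\alpha_1',\alpha_2'$ are positive constants.
The quantity $\partial_\tau F$ lies between $\alpha_1'+\alpha_2'/\lambda$ and
$\alpha_1'+\lambda\alpha_2'$. The break points have velocities in
$[-\lambda\alpha_2',0]$, and their images have velocities in
$[\alpha_1',\alpha_1'+\lambda\alpha_2']$. After rescaling $\tau$, (H3) holds
with $\Lambda=\lambda^2$. Thus the data depend only on $\lambda$.

Countably many such intervals cover all but countably many $\tau$, so Theorem
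\ref{thm-main}\emph{(ii)} gives the upper bound. When $\alpha_2\in\Z$, $F$ is
the translation by $\alpha_1+\alpha_2$. The rotation number is therefore not
constant between two consecutive values of $\tau$ of this kind, and Theorem
\ref{thm-main}\emph{(iii)} gives the lower bound.

For \emph{(ii)}, observe that a decomposition into cylinders persists under
small deformations of the torus. The directions of $\gamma_1,\gamma_2$ and the
numbers $\lambda_1,s_1,s_2$ determine a polygonal model of the torus, and are
recovered from it by smooth formulas. So they are local coordinates on
$\MD(\lambda)$, in the orbifold sense. Every point of $E$ lies in a chart
where the vertical direction has the form $(-1,e^\tau)$, and there we may
replace $s_1,s_2$ with $\alpha_1,\alpha_2$. Countably many such charts cover
$E$.

The locus $\alpha_2\in\Z$ has dimension 4. On its complement, apply
Proposition \ref{prop-multi} to (\ref{return}), with $t=\alpha_1$ and with $y$
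ranging over compact cubes in the other four coordinates. The data depend only
on $\lambda$, so the same $\delta$ serves for all cubes.
\qed

The upper bound on the minimal directions does not require that there be only
two singular points.

\begin{proposition}\label{prop-any}
On a dilation torus with at least one multiplier different from $1$, the
minimal directions have Hausdorff dimension less than $1$.
\end{proposition}

\proof Every closed dilation surface has a closed geodesic that avoids the
singular points \cite[Thm.~1.1]{bgt}. Let $\gamma$ be one, with holonomy
$\mu\ge1$. Take it horizontal, and write the other directions as $(t,1)$.
Parametrize $\gamma$ by $\R/\Z$, affinely if $\mu=1$ and logarithmically if
$\mu>1$. Let $O$ be the open set of $t$ for which every leaf leaving $\gamma$
returns to it, and no return segment contains two singular points. This set
contains all but countably many minimal directions.

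For $t\in O$, the return map has one point $b_j$ for each singular point. The
jump of $\log Df$ there is the logarithm of the multiplier, up to sign.
Between these points the map reads $x\mapsto a(x+ty)+b$ in affine charts of
$\gamma$, with constants $a,y>0$ and $b$. Consequently (H1) and (H2) hold, with
\[
 V=2\log\mu+\sum|\log(\text{multiplier})|,\qquad K=(1+e^V)\log\mu .
\]
Singular points lie at positive height from $\gamma$ along their return
segments, so $b_j'<0<v_j'$. Differentiating $F_t(b_j)=v_j$ gives
\[
 \partial_tF(b_j\pm)=v_j'+DF(b_j\pm)\,|b_j'| .
\]
Hence $v_j'$ and $|b_j'|$ are at most $e^V\partial_tF(b_j\pm)$, and the jumps
of $\log\partial_tF$ are no larger than those of $\log DF$. Between the jumps,
$\log\partial_tF$ varies only through the parametrization of $\gamma$, by
$\log\mu$ in total. So on short compact subintervals of $O$, after rescaling
$t$, (H3) holds with $\Lambda=2e^{2V}$. The data do not depend on the
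subinterval, and Theorem \ref{thm-main}\emph{(ii)} concludes the proof.
\qed

We close with three comments.
\begin{enumerate}
\item Piecewise linear circle homeomorphisms with exactly $B\ge2$ breaks form
a manifold of dimension $2B$. By Proposition \ref{prop-multi}, those with
irrational rotation number have dimension less than $2B$ in every compact
subset, and more than $2B-1$ in total.

\item In (\ref{return}) we have $V\to0$ as $\lambda\to1$. By Theorem
\ref{thm-main}\emph{(iii)}, the dimensions in Theorem \ref{thm-tori} then tend
to 1 and 5, respectively. The dependence of $\delta$ on $\lambda$ is therefore
unavoidable.

\item We do not determine the exact dimensions, and our exponents are not
meant to be sharp. The proof relies on Denjoy's estimates, so it does not
cover dilation surfaces of higher genus.
\end{enumerate}

\appendix

\section{Appendix: Near connections between break points}\label{app}

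Here we prove Proposition \ref{prop-good}. An orbit segment that leads from
one break point to a point very near another can spoil many consecutive
levels. We show that the proportion of parameters for which it does so is
exponentially small in the number of levels spoiled.

For $1\le n<m$, let $\cB(n,m)$ be the union of the cylinders of level $m$ that
contain an irrational parameter with
\begin{equation}\label{near}
 \|\beta_i+l\rho-\beta_j\|\le\eta_m
 \quad\text{for some $i,j$ and some $l$ with }q_{n-1}<l\le q_n .
\end{equation}

\begin{lemma}\label{lem-near}
For every cylinder $J'$ of level $n-1$,
\[
 |\cB(n,m)\cap J'|\le C\theta^{(m-n)/2}|J'| .
\]
\end{lemma}

\proof We may assume that $m-n$ is larger than any given constant depending on
the data. Fix $i,j$ and a cylinder $J\subset J'$ of level $n$, and write
$u:=d_{n-1}$. By Lemmas \ref{lem-phase}(e) and \ref{lem-param}(a),
$u(x)\ge c|J|$ for all $x$. Now $u$ is $C$-Lipschitz in $x$, it obeys
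(\ref{speeds}), and $|b_j'|\le\Lambda$. So $\log u(b_j(t))$ is
$(C/|J|)$-Lipschitz on $J$. Thus $u(b_j(t))\asymp u_0$ on $J$, for some number
$u_0$. Choose $\eps>0$, depending only on the data, so small that
\begin{equation}\label{epsilon}
 |x-b_j|\le\eps u_0\quad\Longrightarrow\quad3\eps u_0\le u(x)\le Cu_0 .
\end{equation}

For $q_{n-1}<l\le q_n$ and $p\in\Z$, set
\[
 G_{l,p}(t):=F_t^l(b_i(t))-b_j(t)-p,\qquad
 W_{l,p}:=\{t\in J:|G_{l,p}(t)|\le\eps u_0\}.
\]
Writing $x_h:=F^h(b_i)$, we have
\[
 G_{l,p}'=Df^{l-1}(x_1)\,v_i'
 +\sum_{h=2}^lDf^{l-h}(x_h)\,\partial_tF(x_{h-1})-b_j' .
\]
All the terms are nonnegative by (H3), so $W_{l,p}$ is an interval. Arguing as
in (\ref{chain}), we get $G_{l,p}'\le Cu(x_l)/|J|$. For a lower bound, keep
only the last $q_{n-1}$ terms of the sum and use Lemma \ref{lem-phase} at
level $n-1$. This gives
\[
 G_{l,p}'\ge c\,d_{n-2}(x_l)\,S_{n-1}\ge c\,u(x_l)/|J'| .
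\]
By (\ref{epsilon}), therefore,
\begin{equation}\label{slope}
 c\,u_0/|J'|\le G_{l,p}'\le Cu_0/|J|\qquad\text{on }W_{l,p}.
\end{equation}

The intervals $W_{l,p}$ are pairwise disjoint. Indeed, the intervals
$I_{n-1}(x_l-p)$ have disjoint interiors, and all extend to the same side of
their base points $x_l-p$. So one of these intervals lies between any two base
points. By (\ref{epsilon}), two base points cannot both be within $\eps u_0$
of $b_j$.

Suppose now that (\ref{near}) holds at an irrational $t\in J$, for our $i$ and
$j$. Then $f^l(b_i)$ lies between $f^{-q_m}(b_j)$ and $f^{q_m}(b_j)$. By Lemma
\ref{lem-phase}, for some $p$,
\[
 |G_{l,p}(t)|\le Cd_m(b_j)\le C\theta^{\,m-n}u_0\le\eps u_0/2 .
\]
The upper bound in (\ref{slope}) then shows that $|W_{l,p}|\ge c|J|$. So at
most $C$ pairs $(l,p)$ occur in this way. For each of them, the lower bound in
(\ref{slope}) confines $t$ to an interval of length $C\theta^{\,m-n}|J'|$.
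Summing over $i,j$ and using Lemma \ref{lem-param}(c), we obtain
\[
 |\cB(n,m)\cap J|\le C\theta^{\,m-n}|J'| .
\]
Add these estimates over the cylinders $J\subset J'$ with
$a_n\le\theta^{-(m-n)/2}$. By Lemma \ref{lem-param}(b), the remaining
cylinders have total length at most $C\theta^{(m-n)/2}|J'|$.
\qed

\proofof{Proposition \ref{prop-good}} By enlarging $C_*$ we may assume that
$N$ is large, and in particular that $M\le3N$. An exceptional cylinder
contains an irrational parameter for which one of the following holds:
\begin{enumerate}
\item some level in $(N,2N]$ violates (G2) with $|l|\le1$;
\item at least $N/4$ levels in $(N,2N]$ violate (G2) with $|l|\ge2$;
\item at least $N/4$ levels in $(N,2N]$ violate (G1).
\end{enumerate}
We bound the total length of the cylinders in each case.

In the first case, by Lemma \ref{lem-phase}(d), either two distinct break
points are within $C\theta^N$ of each other on the circle, or
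$\|v_i-b_j\|\le C\theta^N$ for some $i,j$. The former is impossible for large
$N$. The derivative of $v_i-b_j$ is bounded above, and bounded below by a
positive constant. So the latter confines $t$ to a bounded number of intervals
of length $C_*\theta^N$. By Lemma \ref{lem-param}(c), the cylinders of level
$M$ meeting them have total length at most $C_*\theta^N$.

In the second case, let $n$ be one of the levels in question, and choose
$1\le n'\le n$ with $q_{n'-1}<|l|\le q_{n'}$. Exchanging the two break points
if $l<0$, we see that the cylinder is contained in $\cB(n',n+k)$. To this fact
we attach the \emph{block} $[n'-1,n+k)\subset[0,M)$. It contains $[n,n+1)$ and
has length $L>k$. For large $k$, the factor in Lemma \ref{lem-near} is
$C\theta^{(L-1)/2}\le\theta^{L/4}$.

The union of the blocks has length at least $N/4$. From a finite family of
intervals one can extract a disjoint subfamily covering at least half of the
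union. So there are disjoint blocks whose lengths $L_1,L_2,\dots$ add up to at
least $N/8$. Each $\cB(n',m)$ is a union of cylinders of level $m$, and Lemma
\ref{lem-near} applies inside every cylinder of level $n'-1$. Hence, for a
given family of disjoint blocks, the corresponding sets intersect $J_0$
jointly in measure at most
\[
 |J_0|\prod_h\theta^{L_h/4}\le|J_0|\,\theta^{N/64}\prod_h\theta^{L_h/8}.
\]
At most one block starts at each integer of $[0,M)$. So the sum over all
families is at most
\[
 |J_0|\,\theta^{N/64}\Big(1+\sum_{L>k}\theta^{L/8}\Big)^{3N}.
\]
We fix $k\ge k_0$ so large that this is at most $|J_0|\,\theta^{N/128}$.

In the third case, at least $N/(4k+4)$ of the digits $a_1,\dots,a_M$ exceed
$A$. There are at most $2^{3N}$ choices for their positions. Applying Lemma
\ref{lem-param}(b) at each position, we bound the total length by
\[
 |J_0|\,2^{3N}(C/A)^{N/(4k+4)},
\]
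provided that $A\ge C$. We fix $A$ so large that this is at most
$|J_0|\,2^{-N}$. The constants $k$ and $A$ depend only on the data, and the
three estimates together prove the proposition.
\qed

\end{document}
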